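\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\TF}{\mathrm{TF}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}

\title{Periodicity of atomic structure\\ in the many-body Schr\"odinger model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider ground states of the many-body Schr\"odinger operator for $N\le Z$ electrons around a nucleus of large charge $Z$, with $N$ comparable to $Z$. We prove that the exact one-particle Green's function is approximated in norm by the resolvent of the Thomas-Fermi mean-field operator, down to an energy scale $Z^{1-\delta}$ which is finer than the distance between shells. It follows that the periodicity found by Bjerg and Solovej in the mean-field model is present in the Schr\"odinger atom. At binding energies between $Z^{4/3-\delta}$ and $o(Z^{4/3})$, two neutral atoms a bounded number of periods apart have asymptotically the same Green's function in a given angular momentum sector if and only if their values of $D_{\cl}Z^{1/3}$ agree modulo $1$. For positive ions of charge at least $Z^{1-\delta}$ we reach the outermost electrons: the rescaled spectrum at the ionization threshold converges if and only if $D_{N/Z}Z^{1/3}$ converges modulo $1$, where $D_1=D_{\cl}$. The valence electrons of neutral atoms are not covered.
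\end{abstract}

\tableofcontents

\section{Introduction}

Elements in the same column of the periodic table behave alike, and one would like to derive this from the Schr\"odinger equation. A mathematical form of the question is whether the electronic structure of an atom recurs as the nuclear charge $Z$ tends to infinity.

Bjerg and Solovej \cite{BS} answered this for Fermi's model, in which independent electrons move in the Thomas-Fermi potential. They proved that the mean-field operators converge in the strong resolvent sense along a sequence $Z_n\to\infty$ exactly when $D_{\cl}Z_n^{1/3}$ converges modulo $1$, for an explicit constant $D_{\cl}$. The model itself is postulated in their work. Our purpose is to derive it, together with its periodicity, from the many-body Hamiltonian.

Much is known about large many-body atoms. Thomas-Fermi theory gives the energy and the density to leading order \cite{LS}. The energy is known up to an error $Z^{5/3-\delta}$ by the work of Fefferman and Seco \cite{FS1}, with simplifications by Bach \cite{Bach} and Graf and Solovej \cite{GS}, and with an extension to ions and molecules by Ivrii \cite{Iv1}. A proposed next term, which oscillates in $Z$, was analyzed in \cite{CFS}. Bjerg, Fournais, Hearnshaw and Solovej \cite{BFHS} showed that the distribution of angular momenta follows Thomas-Fermi theory to leading order, and thereby deviates from Madelung's rule. Uniform bounds on the ionization energy and the radius appear in the recent preprint \cite{OAI}. Shell structure has been derived for at most ten electrons in the limit $Z\to\infty$ \cite{FG}, where the interaction is a small perturbation.

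For large $N$ these results do not resolve a single shell. Moving an electron to the next shell with the same angular momentum costs an energy of order $Z$, far below the error in the total energy. We therefore use the energy only to bound the fluctuations of the electrostatic potential. An exact identity then converts this bound into information about each individual orbital.

\subsection{The many-body atom and its mean field}

We use the units of \cite{BS}. With $v(x)=|x|^{-1}$, the Hamiltonian is
\[
H_N=\sum_{j=1}^N\bigl(-\Delta_j-Zv(x_j)\bigr)+\sum_{i<j}v(x_i-x_j)
\quad\text{on}\quad \mathcal H_N=\bigwedge^N L^2(\R^3;\mathbb C^2).
\]
Let $E_N$ be the bottom of its spectrum and $I_N=E_{N-1}-E_N$ the ionization energy. For $N\le Z$ a ground state exists by Zhislin's theorem. Throughout, $\Psi$ is \emph{any} normalized ground state, $\gamma$ is its one-particle density matrix and $\rho$ its density.

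The many-body substitute for a one-particle resolvent is the \emph{\textbf{Green's function}} $G_\Psi(z)$, $\operatorname{Im}z>0$. In terms of creation and annihilation operators it is defined by
\begin{align*}
\langle u,G_\Psi(z)u\rangle={}&\langle a^*(u)\Psi,(H_{N+1}-E_N-z)^{-1}a^*(u)\Psi\rangle\\
&+\langle a(u)\Psi,(E_N-H_{N-1}-z)^{-1}a(u)\Psi\rangle .
\end{align*}
We write $G(z)$ for its average over spatial rotations. Let $P_\ell$ be the projection onto angular momentum $\ell$, and let $\{u_j\}$ be an orthonormal basis of its range. The \emph{\textbf{spectral measure}} in this sector is $A_\ell=A_\ell^-+A_\ell^+$, where
\begin{align*}
A^-_\ell(S)&=\frac1{2(2\ell+1)}\sum_j\|\one_S(E_N-H_{N-1})a(u_j)\Psi\|^2,\\
A^+_\ell(S)&=\frac1{2(2\ell+1)}\sum_j\|\one_S(H_{N+1}-E_N)a^*(u_j)\Psi\|^2 .
\end{align*}
The first measure lives on $(-\infty,-I_N]$ and records the energies needed to remove an electron. The second lives on $[-I_{N+1},\infty)$ and records the energies of an added electron. No mean field enters these definitions. For independent electrons, $G$ would be the one-particle resolvent and $A_\ell$ would give mass one to each level.

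We turn to Thomas-Fermi theory, see \cite{LS,Lieb1}. Put $\kappa=Z^{1/3}$ and $\lambda=N/Z$. The Thomas-Fermi density of mass $N$, its potential $\Phi$ and its chemical potential $-\mu\le0$ satisfy
\[
\Phi=Zv-\rho^{\TF}*v,\qquad \rho^{\TF}=\frac1{3\pi^2}[\Phi-\mu]_+^{3/2}.
\]
They scale as $\Phi(x)=\kappa^4\phi(\kappa|x|)$ and $\mu=\kappa^4m$, where $\phi$ and $m$ depend only on $\lambda$. The mean-field operator is
\[
h=-\Delta-\Phi\quad\text{on } L^2(\R^3;\mathbb C^2),
\]
and $h_\ell=-d^2/dr^2+\ell(\ell+1)r^{-2}-\Phi$ denotes its radial part. For $N=Z$ we have $\mu=0$, and $h$ is the operator $H_Z^{\TF}$ of \cite{BS}. For $\omega<0$ define
\begin{equation}\label{nu}
\nu(\omega)=\frac1\pi\int_0^\infty[\Phi(r)+\omega]_+^{1/2}\,dr,\qquad \Omega(\omega)=\frac1{\nu'(\omega)} .
\end{equation}
The levels of $h_\ell$ lie near the points where $\nu$ is an integer. Thus $\Omega$ is the distance between shells, and it is of order $Z$ when $|\omega|$ is of order $Z^{4/3}$. Finally,
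\[
D_\lambda=\frac1\pi\int_0^\infty[\phi(r)-m]_+^{1/2}\,dr
\]
is continuous in $\lambda$, and $D_1=D_{\cl}$ is the constant of \cite{BS}.

\subsection{Main result on neutral atoms}

We compare two neutral atoms near a common energy, in units of the distance between shells. Vague convergence means convergence on continuous functions of compact support.

\begin{theorem}\label{neutral}
There is a $\delta>0$ such that the following holds for every $\ell\in\mathbb N_0$. Let $Z_n,\widetilde Z_n\to\infty$ be integers with $\widetilde Z_n^{1/3}-Z_n^{1/3}$ bounded, and let
\[
\omega_n\le-Z_n^{4/3-\delta},\qquad \omega_n=o(Z_n^{4/3}).
\]
Let $G_n,A_{\ell,n}$ and $\widetilde G_n,\widetilde A_{\ell,n}$ belong to any ground states of the neutral atoms $Z_n$ and $\widetilde Z_n$. Put $\Omega_n=\Omega(\omega_n)$, computed for $Z_n$, and $z_n=\omega_n+i\Omega_n$. Then the following are equivalent:
\begin{itemize}
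\item[(i)] $D_{\cl}\bigl(\widetilde Z_n^{1/3}-Z_n^{1/3}\bigr)\to0$ \textup{(mod $1$)};
\item[(ii)] $A_{\ell,n}(\omega_n+\Omega_n\,\cdot\,)-\widetilde A_{\ell,n}(\omega_n+\Omega_n\,\cdot\,)\to0$ vaguely;
\item[(iii)] $\Omega_n\,\|(G_n(z_n)-\widetilde G_n(z_n))P_\ell\|\to0$.
\end{itemize}
\end{theorem}

In words, the two atoms have the same spectral lines and the same orbitals in this energy range exactly when they belong to the same group in the sense of \cite{BS}.

The theorem concerns electrons far outside the Thomas-Fermi length $Z^{-1/3}$, but it does not reach the valence electrons, whose binding energies are of order one. In particular, we do not decide whether the ionization energy of the neutral atom converges along the sequences of \cite{BS}. For ions we do reach the outermost electrons.

Section~\ref{sec2} states the results for atoms and ions together. The proofs are given in Section~\ref{sec3}, except for the treatment of the ionization threshold, which is the subject of Section~\ref{sec4}.

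\section{Main results for atoms and ions}\label{sec2}

Fix $\lambda_0\in(0,1)$, $M\ge1$ and $\ell\in\mathbb N_0$. We assume from now on that $Z$ is large and that $\lambda_0Z\le N\le Z$, where $Z$ need not be an integer. Constants $C,c>0$ may depend on $\lambda_0$, $M$ and $\ell$, but not on $N$, $Z$ or $\Psi$. The exponent $\delta>0$ depends only on $\lambda_0$.

The first result derives the mean-field model. It applies to all angular momenta at once, and to energies on both sides of the ionization threshold.

\begin{theorem}\label{green}
For $|\operatorname{Re}z|\le MZ^{4/3}$ and $0<\operatorname{Im}z\le MZ$,
\[
\|G(z)-(h-z)^{-1}\|\le\frac{CZ^{1-\delta}}{(\operatorname{Im}z)^2}.
\]
\end{theorem}

The error is small compared with $(\operatorname{Im}z)^{-1}$ once $\operatorname{Im}z\gg Z^{1-\delta}$, so individual shells are resolved. The next result says that the exact spectral measure consists of sharp lines of weight one. It is an asymptotic many-body form of Koopmans' theorem \cite{Koop}.

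\begin{theorem}\label{stair}
For $-MZ^{4/3}\le\omega\le-Z^{4/3-2\delta}$ and $\varepsilon=CZ^{-\delta}$,
\[
\lfloor\nu(\omega)-\varepsilon\rfloor-\ell-\varepsilon\ \le\ A_\ell\bigl((-\infty,\omega]\bigr)\ \le\ \lfloor\nu(\omega)+\varepsilon\rfloor-\ell+\varepsilon .
\]
\end{theorem}

For $\tau\in\R/\mathbb Z$, let $\mathsf C_\tau$ be the measure with a unit point mass at each point of $\mathbb Z-\tau$. This circle of measures takes the place of the infinite atoms of \cite{BS}.

\begin{theorem}\label{ions}
Consider ground states of ions with $Z_n\to\infty$ and $\lambda_0Z_n\le N_n\le Z_n-Z_n^{1-\delta}$. Put $\Omega_n=\Omega(-\mu_n)$ and $\nu_n=D_{N_n/Z_n}Z_n^{1/3}$. The measures
\[
A_{\ell,n}(-I_{N_n}+\Omega_n\,\cdot\,)
\]
converge vaguely if and only if $\nu_n\to\tau$ \textup{(mod $1$)} for some $\tau\in[0,1)$. The limit is then $\mathsf C_\tau$.

If $\tau\ne0$, then with probability tending to one the electrons of angular momentum $\ell$ form closed shells: all orbitals in the lowest $\lfloor\nu_n\rfloor-\ell$ levels of $h_\ell$ are occupied, and no other orbital of angular momentum $\ell$ is. Moreover,
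\[
\Tr[\gamma_nP_\ell]=2(2\ell+1)\bigl(\lfloor\nu_n\rfloor-\ell\bigr)+o(1).
\]
\end{theorem}

\noindent\textbf{Remark.} For a fixed ratio $N/Z=\lambda<1$, this is a periodic law in $Z^{1/3}$ with period $1/D_\lambda$. For $\tau\neq0$, the first removal line of angular momentum $\ell$ lies at the binding energy $I_N+(\tau+o(1))\Omega$. Its distance from the threshold thus grows through each period and drops when a new shell is filled. The ratio $N/Z$ is also allowed to tend to $1$, in which case $D_{N/Z}\to D_{\cl}$.

\section{Proofs}\label{sec3}

\subsection{First reductions}

We collect the known results that we use. The following properties of Thomas-Fermi theory are standard \cite{LS,Lieb1} and uniform in $\lambda$. The function $r\phi(r)$ is positive, convex, non-increasing and at most $1$, and
\begin{equation}\label{TF}
\begin{gathered}
|\phi-r^{-1}|+|r\phi'+r^{-1}|\le C,\qquad \phi/r\le-\phi'\le r^{-2},\\
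0<\phi''\le Cr^{-3},\qquad \phi-m\le Cr^{-4}.
\end{gathered}
\end{equation}
Both $\phi$ and $m$ depend continuously on $\lambda$, and $m$ is decreasing and comparable to $(1-\lambda)^{4/3}$. The Lieb-Thirring inequality and the virial theorem give $\|\rho\|_{5/3}\le CZ^{7/5}$.

The one deep input is a consequence of the energy asymptotics. Write $\|f\|_{\mathcal C}^2=\iint f(x)v(x-y)f(y)\,dx\,dy$, and let $(h+\mu)_\pm\ge0$ be the positive and negative parts of $h+\mu$.

\begin{theorem}[\cite{FS1,Bach,GS} for $N=Z$; \cite{Iv1,Iv2} for $N\le Z$]\label{known}
There is a $\delta_0>0$ such that
\[
K:=\Tr[(h+\mu)_+\gamma]+\Tr[(h+\mu)_-(1-\gamma)]\le CZ^{5/3-\delta_0},\qquad
\|\rho-\rho^{\TF}\|_{\mathcal C}^2\le CZ^{5/3-\delta_0}.
\]
\end{theorem}

These are the two non-negative terms which are dropped in the lower bound for $E_N$. They are therefore controlled by the difference between the upper and the lower bound in the Dirac-Schwinger theorem. The second estimate is (25.1.27) with Remark 25.1.4 in \cite{Iv1}. The first is the estimate from \cite{Iv2} behind formula (2.1) of \cite{Iv3}. We set
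\[
2\delta_1=\min\{\delta_0,1/180\}.
\]

Next we put addition and removal into a single space. On $\mathcal H_{N+1}\oplus\mathcal H_{N-1}$ define
\[
\cL_0=(H_{N+1}-E_N)\oplus(E_N-H_{N-1}),\qquad J_0u=\bigl(a^*(u)\Psi,\ \overline{a(u)\Psi}\bigr).
\]
The map $J_0$ is a linear isometry, and it sends $H^2$ into the domain of $\cL_0$. Since the Hamiltonians commute with complex conjugation, $G_\Psi(z)=J_0^*(\cL_0-z)^{-1}J_0$. The failure of $J_0$ to intertwine $h$ and $\cL_0$ is governed by
\[
W(x)=\sum_{j=1}^Nv(x-x_j)-\rho^{\TF}*v(x),\qquad \sigma(x)^2=\|W(x)\Psi\|^2+\rho*v^2(x).
\]

\begin{lemma}\label{sumrule}
For $u\in H^2(\R^3;\mathbb C^2)$,
\[
\|(\cL_0J_0-J_0h)u\|^2\le2\int\sigma(x)^2|u(x)|^2\,dx .
\]
\end{lemma}

The identity in the proof is the second-moment sum rule known in physics, see for example \cite{VZN}. The cancellation between addition and removal is also what makes anticommutators of cubic operators useful for the electron gas \cite{CHN}.

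\begin{proof}
Let $x,y$ include spin, let $Y$ stand for $N-1$ further variables, and put $w(x)=\sum_{y_j\in Y}v(x-y_j)-\rho^{\TF}*v(x)$. Define
\begin{align*}
F(x,y,Y)&=u(x)\bigl(w(x)+v(x-y)\bigr)\Psi(y,Y),\\
F_1(x,y,Y)&=v(x-y)u(y)\Psi(x,Y).
\end{align*}
Both are square integrable by Hardy's inequality, and
\[
\|F\|^2=\int|u(x)|^2\|W(x)\Psi\|^2\,dx,\qquad N\|F_1\|^2=\int|u|^2\,\rho*v^2 .
\]
Let $\mathcal A$ be the antisymmetrizing projection and let $\mathcal T$ exchange $x$ and $y$. The equation $H_N\Psi=E_N\Psi$ gives
\begin{align*}
(H_{N+1}-E_N)a^*(u)\Psi-a^*(hu)\Psi&=\sqrt{N+1}\,\mathcal AF,\\
(E_N-H_{N-1})a(u)\Psi-a(hu)\Psi&=\sqrt N\int\overline{u(x)}\,w(x)\Psi(x,Y)\,dx .
\end{align*}
The squared norm of the first vector is $\|F\|^2-N\langle F,\mathcal TF\rangle$. As $F-\mathcal TF_1=u(x)w(x)\Psi(y,Y)$, that of the second is $N\langle F-\mathcal TF_1,\mathcal TF-F_1\rangle$. The term $N\langle F,\mathcal TF\rangle$ cancels in their sum, which equals
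\[
\|F\|^2-2N\operatorname{Re}\langle F,F_1\rangle+N\langle\mathcal TF_1,F_1\rangle .
\]
For fixed $x$, the function $F$ is antisymmetric in $(y,Y)$, while $F_1$ is the product of a function of $y$ and an antisymmetric function of $Y$. Antisymmetrizing such a product multiplies its norm by at most $N^{-1/2}$, because $\|a^*(f)\|\le\|f\|$. Hence $|\langle F,F_1\rangle|\le N^{-1/2}\|F\|\|F_1\|$, and the sum is at most $(\|F\|+\sqrt N\|F_1\|)^2$.
\end{proof}

To average over rotations, let $\cL$ act as $\cL_0$ in each fibre of $L^2(SO(3);\mathcal H_{N+1}\oplus\mathcal H_{N-1})$, with normalized Haar measure. Put $(Ju)(\mathcal R)=J_0(u\circ\mathcal R)$ and $X=\cL J-Jh$. Then $J$ is an isometry, $G(z)=J^*(\cL-z)^{-1}J$, and
\begin{equation}\label{X}
\|Xu\|^2\le2\int\bar\sigma^2(|x|)\,|u(x)|^2\,dx ,
\end{equation}
where $\bar\sigma^2(r)$ is the mean of $\sigma^2$ over the sphere $S_r=\{|x|=r\}$.

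\subsection{Fluctuations of the electrostatic potential}

\begin{pro}\label{fluct}
For all $r>0$ we have $\bar\sigma^2(r)\le CZ^{5/3-2\delta_1}/r$. Moreover, $\int_Z^\infty\bar\sigma^2\,dr\le CZ$.
\end{pro}

\begin{proof}
We use the decomposition of Fefferman and de la Llave \cite{FL},
\[
v(x-x')=\int\one_B(x)\one_B(x')\,dB,\qquad dB=\frac{ds\,dy}{\pi s^5},
\]
where $B$ is the ball with centre $y$ and radius $s$. Let $n_B$ be the number of electrons in $B$, and let $\rho(B)$ and $\operatorname{Var}n_B$ be its mean and variance in the state $\Psi$.

\emph{Step 1: $\gamma$ is close to a projection.} Let $P=\one(h+\mu\le-Z)$. We claim that $\Tr P\ge N-CZ^{29/30}$. Scale $x\to x/\kappa$ and use Dirichlet bracketing in cubes of side $\kappa^{-1/2}$ within $\kappa^{-1/15}\le|x|\le\kappa^{1/15}$. By \eqref{TF}, the omitted region carries a Thomas-Fermi mass at most $CZ\kappa^{-1/10}$. In each cube $\phi\le\kappa^{1/15}$, and $\phi$ varies by at most $C\kappa^{2/15-1/2}$. The total error from this variation, from the energy shift and from counting lattice points is therefore also at most $CZ\kappa^{-1/10}$. This proves the claim.

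Since $\Tr P(1-\gamma)\le K/Z$, we obtain
\[
\Tr(\gamma-\gamma^2)\le\Tr P(1-\gamma)+\Tr(1-P)\gamma=2\Tr P(1-\gamma)+N-\Tr P\le CZ^{29/30}.
\]

\emph{Step 2: the variance on a family of balls.} Put
\[
c_B=\operatorname{Var}n_B-\rho(B)+\Tr(\one_B\gamma\one_B\gamma).
\]
Then $\frac12\int c_B\,dB$ is $E_N$ minus the Hartree-Fock functional of $\gamma$. By Lieb's variational principle \cite{Lieb2} it is non-positive. Bach's correlation inequality \cite{Bach} states that
\[
c_B\ge-b_B,\qquad b_B:=C\rho(B)\min\{1,\rho_T(B)^{1/2}\},
\]
where $\rho_T\le\rho$ is the density of $\gamma-\gamma^2$. For any measurable weight $0\le\theta(B)\le1$ it follows that $\int\theta c_B\,dB\le\int(c_B+b_B)\,dB\le\int b_B\,dB$. Hence
\begin{equation}\label{var}
\int\theta(B)\operatorname{Var}n_B\,dB\le\int\theta(B)\rho(B)\,dB+\int b_B\,dB .
\end{equation}
Balls of radius $s\ge s_*$ contribute at most $CN/s_*$ to the last integral. By the inequalities of H\"older and Young, the remaining balls contribute at most
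\[
Cs_*^{1/2}\|\rho\|_{5/3}\|\rho_T\|_{5/4}^{1/2}\le Cs_*^{1/2}\|\rho\|_{5/3}^{5/4}\|\rho_T\|_1^{1/4}\le Cs_*^{1/2}Z^{2-1/120}.
\]
Choosing $s_*=Z^{-2/3+1/180}$ gives $\int b_B\,dB\le CZ^{5/3-1/180}$.

\emph{Step 3: the choice of weight.} For a finite signed measure $\eta$ we have $v*\eta(x)=\int\one_B(x)\eta(B)\,dB$. Let $g(s)=r\min\{1,s/r\}^{4/3}$. Then
\[
\int\one_B(x)g(s)\,dB=\frac43\int_0^\infty g(s)s^{-2}\,ds=\frac{16}3 .
\]
A ball of radius $s$ covers at most the fraction $\min\{1,s/r\}^2$ of $S_r$. The Cauchy-Schwarz inequality with weight $g$ therefore gives
\begin{equation}\label{sphere}
\frac1{|S_r|}\int_{S_r}|v*\eta|^2\le\frac Cr\int\theta_r(B)\,\eta(B)^2\,dB,
\end{equation}
where $\theta_r(B)=\min\{1,s/r\}^{2/3}$ if $B$ meets $S_r$, and $\theta_r(B)=0$ otherwise.

Apply \eqref{sphere} with $\eta$ equal to the sum of the $N$ point charges minus $\rho^{\TF}$, and take the expectation. Apply it also to a single point charge, and integrate against $\rho$. Adding the results and using \eqref{var} and Theorem~\ref{known}, we get
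\begin{align*}
r\bar\sigma^2(r)&\le C\int\theta_r(B)\bigl(\operatorname{Var}n_B+\rho(B)\bigr)\,dB+C\|\rho-\rho^{\TF}\|_{\mathcal C}^2\\
&\le C\int\theta_r(B)\rho(B)\,dB+CZ^{5/3-2\delta_1}.
\end{align*}
A ball which contains $x$ and meets $S_r$ has radius at least $d/2$, where $d=\bigl||x|-r\bigr|$. Thus the last integral is at most $C\int\rho k$, with
\[
k(x)=\min\{d^{-1},r^{-2/3}d^{-1/3}\}.
\]
Where $k>\kappa$ we have $d<\kappa^{-1}$ and $d<\kappa^{-3}r^{-2}$. Treating $d\le r$ and $d>r$ separately,
\[
\int_{k>\kappa}k^{5/2}\le Cr^{1/3}\int_0^{\kappa^{-3}r^{-2}}t^{-5/6}\,dt+C\int_0^{1/\kappa}t^{-1/2}\,dt\le C\kappa^{-1/2}.
\]
So $\int\rho k\le\kappa N+C\kappa^{-1/5}\|\rho\|_{5/3}\le CZ^{4/3}$, and the first assertion follows.

For the second, the Cauchy-Schwarz inequality gives $\sigma^2\le CN(\rho+\rho^{\TF})*v^2$. It remains to note that $\int_{|x|>Z}|x|^{-2}|x-y|^{-2}\,dx\le C/Z$ uniformly in $y$.
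\end{proof}

\subsection{Proof of Theorem \ref{green}}

By \eqref{X} and Proposition~\ref{fluct}, we must show that a state of well-defined energy spends little time near the nucleus. This is a localized virial theorem.

\begin{lemma}\label{virial}
For $|\omega|\le MZ^{4/3}$ and $u\in H^2$,
\[
\int\frac{|u|^2}{|x|}\le C\kappa\bigl(\|u\|^2+Z^{-2}\|(h-\omega)u\|^2\bigr),
\]
with a constant which does not depend on the angular momentum.
\end{lemma}

\begin{proof}
By density and expansion in spherical harmonics, it suffices to treat a real, smooth radial function $U=O(r^{\ell+1})$ of bounded support, for arbitrary $\ell$. Let $F=(h_\ell-\omega)U$ and $f(r)=r\chi(\kappa r)$, where $\chi$ is smooth and non-increasing, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Integration by parts gives
\[
\int F(2fU'-f'U)=\int\Bigl[f\Phi'+2f'(\Phi+\omega)+\tfrac12f'''+2\ell(\ell+1)\frac{f-rf'}{r^3}\Bigr]U^2 .
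\]
The last term in the bracket is non-negative. By \eqref{TF}, the sum of the others is at least $Z/r-C\kappa^4$ for all $r$. In the same way,
\begin{align*}
\|fU'\|^2&\le\int f^2UF+\int\bigl[\tfrac12(f^2)''+f^2(\Phi+\omega)\bigr]U^2\\
&\le C\kappa^2\|U\|^2+C\kappa^{-6}\|F\|^2 .
\end{align*}
Together these give $Z\int U^2/r\le C\kappa^4\|U\|^2+C\kappa^{-2}\|F\|^2$.
\end{proof}

Combining \eqref{X}, Proposition~\ref{fluct} and Lemma~\ref{virial}, we arrive at the central estimate
\begin{equation}\label{width}
\|Xu\|\le CZ^{1-\delta_1}\bigl(\|u\|+Z^{-1}\|(h-\omega)u\|\bigr),\qquad|\omega|\le MZ^{4/3}.
\end{equation}
With $\omega=\operatorname{Re}z$ it yields $\|X(h-z)^{-1}\|\le CZ^{1-\delta_1}/\operatorname{Im}z$. Since
\[
G(z)-(h-z)^{-1}=-J^*(\cL-z)^{-1}X(h-z)^{-1},
\]
Theorem~\ref{green} follows, with $\delta_1$ in place of $\delta$. \hfill$\square$

\subsection{The mean-field levels and orbitals}

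We need the JWKB approximation with an error that is uniform in the energy. The matching with Bessel functions at the origin is the one used in \cite{BS} at zero energy. Write $\omega=-e\kappa^4$ with $0<e\le M$. The symbol $C_e$ denotes a quantity of the form $Ce^{-p}$, where $p$ is an absolute constant. Let $\cN_\ell(\omega)$ be the number of eigenvalues of $h_\ell$ in $(-\infty,\omega]$. We have
\[
\nu(\omega)=\kappa\mathsf D(e),\qquad \mathsf D(e)=\frac1\pi\int_0^\infty[\phi-e]_+^{1/2}\,dr,\qquad T(e):=-\mathsf D'(e)=\frac Z{\Omega(\omega)} .
\]

\begin{lemma}\label{wkb}
There is an absolute $\beta>0$ such that the following holds.
\begin{itemize}
\item[a)] $T$ is decreasing, $c\le T(e)\le C_e$, and $|T'(e)|\le C_e$.
\item[b)] For $e\ge\kappa^{-\beta}$, $\ \cN_\ell(\omega)=\lfloor\nu(\omega)-\ell+O(C_e\kappa^{-1/10})\rfloor$.
\item[c)] If moreover $\omega$ is an eigenvalue of $h_\ell$, its normalized real eigenfunction is, up to sign, within $C_e\kappa^{-1/20}$ in $L^2$ of the function
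\[
U^{\mathrm{sc}}(r)=\Bigl(\frac{\Omega(\omega)}\pi\Bigr)^{1/2}(\Phi(r)+\omega)^{-1/4}\sin\Bigl(\int_r^\infty[\Phi+\omega]_+^{1/2}+\frac\pi4\Bigr),
\]
extended by zero where $\Phi+\omega\le0$.
\end{itemize}
\end{lemma}

\begin{proof}
a) Let $R(y)$ be the inverse function of $\phi$. By \eqref{TF}, $R\le y^{-1}$, $|R'|\le y^{-2}$ and $|R''|\le Cy^{-3}$, and $|R'|$ is decreasing. The monotonicity and the upper bounds follow from
\[
T(e)=\frac1{2\pi}\int_0^{R(e)}(\phi-e)^{-1/2}\,dr=\frac1{2\pi}\int_0^\infty s^{-1/2}|R'(e+s)|\,ds .
\]
The lower bound follows from $\phi\le1/r$ and $R(e)\ge c$.

b) After scaling, the eigenvalue equation is
\[
U''+\mathcal QU=0,\qquad\mathcal Q=\kappa^2q-\ell(\ell+1)r^{-2},\qquad q=\phi-e .
\]
Let $R=R(e)$. As $r\phi$ is non-increasing, $q\ge e(R-r)/r$ on $(0,R)$. Let $U_-$ be the solution regular at $0$ and $U_+$ the solution decaying at infinity. For $r<R$ define Pr\"ufer angles by
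\[
\cot\vartheta_\mp=\pm\frac{U_\mp'}{\kappa q^{1/2}U_\mp},
\]
normalized so that $\lfloor\vartheta_\mp/\pi\rfloor$ counts the zeros of $U_\mp$ in $(0,r]$ and $[r,\infty)$ respectively. Sturm's oscillation theorem gives $\cN_\ell(\omega)=\lfloor(\vartheta_-+\vartheta_+)/\pi\rfloor$. We compute the angles in three regions, separated by $r_0=\kappa^{-1}$ and $r_1=R-s_0$, where $s_0=\kappa^{-3/5}$. The asymptotics of the special functions can be found in \cite{Olver}.

On $(0,r_0]$ we have $(\kappa-C)^2/r\le\kappa^2q\le(\kappa+C)^2/r$. The comparison equations have the regular solutions $r^{1/2}J_{2\ell+1}(2(\kappa\pm C)r^{1/2})$. Sturm's comparison theorem and the asymptotics of the Bessel function and its zeros give
\[
\vartheta_-(r_0)=\kappa\int_0^{r_0}q^{1/2}-\bigl(\ell+\tfrac14\bigr)\pi+O(\kappa^{-1/2}).
\]

On $[r_1,R+s_0]$ the coefficient $\mathcal Q$ lies between the two functions $\kappa^2\alpha(R\pm C_es_0^2-r)$, where $\alpha=|\phi'(R)|\ge e^2$. Further out it is negative, so $U_+'/U_+\le0$ at $R+s_0$. A solution of either comparison equation with this property is a multiple of the Airy function $\mathrm{Ai}$, up to an exponentially small admixture of $\mathrm{Bi}$. Hence
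\[
\vartheta_+(r_1)=\kappa\int_{r_1}^Rq^{1/2}+\frac\pi4+O\bigl(C_e(\kappa^{-1}s_0^{-3/2}+\kappa s_0^{5/2})\bigr).
\]

On $[r_0,r_1]$ write a solution as $U=bq^{-1/4}\sin\vartheta$, $U'=b\kappa q^{1/4}\cos\vartheta$. Then
\[
\vartheta'=\kappa q^{1/2}+\frac{q'}{4q}\sin2\vartheta+O\Bigl(\frac1{\kappa q^{1/2}r^2}\Bigr),\qquad
\frac{b'}b=-\frac{q'}{4q}\cos2\vartheta+O\Bigl(\frac1{\kappa q^{1/2}r^2}\Bigr).
\]
We integrate the oscillating terms by parts, using the first equation. On any subinterval, $\vartheta-\kappa\int q^{1/2}$ and $\log b$ then vary by at most
\[
\frac C\kappa\Bigl(\sup\frac{|q'|}{q^{3/2}}+\int_{r_0}^{r_1}\Bigl(\frac{|q''|}{q^{3/2}}+\frac{q'^2}{q^{5/2}}+\frac1{q^{1/2}r^2}\Bigr)\Bigr)\le\frac{C_e}\kappa\bigl(r_0^{-1/2}+s_0^{-3/2}\bigr).
\]
All errors are $O(C_e\kappa^{-1/10})$, which is small if $\beta$ is. Adding the three contributions proves b).

c) Let $U$ be the normalized eigenfunction in the scaled variable, and let $b=b(r_1)$. By the last step, on $[r_0,r_1]$,
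\[
U=bq^{-1/4}\Bigl(\sin\Bigl(\kappa\int_r^Rq^{1/2}+\frac\pi4\Bigr)+O(C_e\kappa^{-1/10})\Bigr).
\]
One integration by parts shows that the mass of $U$ on this interval is $b^2(\pi T(e)+O(C_e\kappa^{-1/10}))$.

The mass on $(0,r_0)$ is at most $Cr_0$ by Lemma~\ref{virial}. From $r_1$ up to the zero of $\mathcal Q$, both $\mathcal Q$ and $U'^2+\mathcal QU^2$ are decreasing. Therefore $|U|\le C_eb\kappa s_0^{5/4}=C_eb\kappa^{1/4}$ there. Beyond that zero $|U|$ decreases, and beyond $R+s_0$ it decays exponentially at a rate at least $\kappa s_0^{1/2}/C_e$. So the mass on $(r_1,\infty)$ is at most $C_eb^2\kappa^{-1/10}$. This determines $b$. The scaled $U^{\mathrm{sc}}$ has mass at most $C_es_0^{1/2}$ outside $[r_0,r_1]$, and c) follows.
\end{proof}

\subsection{Proof of Theorem \ref{stair}}

The norm estimate \eqref{width} does not yet exclude that many distant orbitals together put weight between the lines. For this we need Hilbert-Schmidt bounds. Put
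\[
\|Y\|_\ell^2=\frac{\Tr[P_\ell Y^*YP_\ell]}{2(2\ell+1)},\qquad\text{so that}\qquad A_\ell(S)=\|\one_S(\cL)J\|_\ell^2 ,
\]
and set $t=Z^{1-\delta_1/2}$.

\begin{pro}\label{leak}
For $\omega=-e\kappa^4$ with $2\kappa^{-\beta}\le e\le M$,
\[
\|\one(\cL\le\omega)J\one(h>\omega+t)\|_\ell^2+\|\one(\cL>\omega)J\one(h\le\omega-t)\|_\ell^2\le C_eZ^{-\delta_1}.
\]
\end{pro}

\begin{proof}
Consider the first term, and let $\Pi=\one(\cL\le\omega)$. For $\Theta=2^jt$, $j\ge0$, let $Q_\Theta=\one(\Theta<h-\omega\le2\Theta)$. Differentiation in $s$ shows that
\[
\Pi JQ_\Theta=-\int_0^\infty \exp\bigl(s(\cL-\omega)\bigr)\,\Pi XQ_\Theta\,\exp\bigl(-s(h-\omega)\bigr)\,ds .
\]
Hence $\|\Pi JQ_\Theta\|_\ell\le\Theta^{-1}\|XQ_\Theta\|_\ell$. The second term is treated in the same way, with dyadic blocks below $\omega$ and the signs in the exponents reversed. It remains to sum $\Theta^{-2}\|XQ_\Theta\|_\ell^2$.

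If $\Theta\le|\omega|/4$, the block contains at most $C_e(1+\Theta/Z)$ eigenvalues of $h_\ell$, by Lemma~\ref{wkb}. Each normalized eigenfunction satisfies $\|Xu\|\le CZ^{1-\delta_1}$, by \eqref{width}. These blocks contribute at most $C_eZ^{2-2\delta_1}t^{-2}=C_eZ^{-\delta_1}$.

If $\Theta>|\omega|/4$, let $\{U_i\}$ be an orthonormal basis of the corresponding spectral subspace of $h_\ell$. Since $\Phi\le Z/r$, every normalized $U$ in this subspace satisfies $\|U'\|^2\le k^2:=C(\Theta+Z^2)$. Thus
\[
\sum_i|U_i(r)|^2=\sup_U|U(r)|^2\le\min\{k^2r,2k\}.
\]
By \eqref{X} and both parts of Proposition~\ref{fluct},
\[
\|XQ_\Theta\|_\ell^2\le2\int_0^\infty\bar\sigma^2(r)\min\{k^2r,2k\}\,dr\le CZ^{5/3-2\delta_1}k\log(kZ).
\]
These blocks contribute at most $CZ^{8/3-2\delta_1}\omega^{-2}\log Z\le C_eZ^{-\delta_1}$.
\end{proof}

Since $J$ is an isometry, Proposition~\ref{leak} gives
\[
\cN_\ell(\omega-t)-C_eZ^{-\delta_1}\le A_\ell\bigl((-\infty,\omega]\bigr)\le\cN_\ell(\omega+t)+C_eZ^{-\delta_1}.
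\]
By Lemma~\ref{wkb}, $\cN_\ell(\omega\pm t)=\lfloor\nu(\omega)-\ell+O(C_eZ^{-\delta_1/2})\rfloor$. We now fix $\delta>0$ so small that $e\ge Z^{-2\delta}$ implies $e\ge2\kappa^{-\beta}$, $e\ge\kappa^{-1/4}$ and $C_eZ^{-\delta_1/2}\le CZ^{-\delta}$, for all the $C_e$ that occur. This proves Theorem~\ref{stair}. \hfill$\square$

\begin{cor}\label{comb}
Along any sequence with $Z\to\infty$ and $-MZ^{4/3}\le\omega\le-2Z^{4/3-2\delta}$,
\[
A_\ell(\omega+\Omega(\omega)\,\cdot\,)-\mathsf C_{\nu(\omega)}\longrightarrow0\quad\text{vaguely}.
\]
The same holds with $A_\ell$ replaced by the eigenvalue counting measure of $h_\ell$.
\end{cor}

\begin{proof}
By Lemma~\ref{wkb} a), $\nu(\omega+x\Omega)=\nu(\omega)+x+O(C_e/\kappa)$ for bounded $x$. Passing to a subsequence, we may assume that $\nu(\omega)\to\tau$ modulo $1$. By Theorem~\ref{stair} and Lemma~\ref{wkb} b), the mass of any interval with endpoints outside $\mathbb Z-\tau$ then tends to its $\mathsf C_\tau$-mass.
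\end{proof}

\subsection{Proof of Theorem \ref{neutral}}

Here $\lambda=1$. We drop the index $n$, mark quantities of the second atom with a tilde, and note that $e=|\omega|\kappa^{-4}\to0$. As $e\to0$ we have $\mathsf D(e)\to D_{\cl}$ and $T(e)\to\infty$. Since $T$ is decreasing, also
\[
eT(e)\le2\bigl(\mathsf D(e/2)-\mathsf D(e)\bigr)\longrightarrow0 .
\]
At fixed $\omega$ we have $\partial_\kappa\bigl(\kappa\mathsf D(|\omega|\kappa^{-4})\bigr)=\mathsf D(e)+4eT(e)$. Because $\widetilde\kappa-\kappa$ is bounded, this gives
\begin{equation}\label{period}
\widetilde\nu(\omega)-\nu(\omega)=D_{\cl}(\widetilde\kappa-\kappa)+o(1).
\end{equation}
Lemma~\ref{wkb} a) gives $\widetilde\Omega/\Omega\to1$. The map $\tau\mapsto\mathsf C_\tau$ is continuous and injective on the compact space $\R/\mathbb Z$. So Corollary~\ref{comb} and \eqref{period} show that (i) and (ii) are equivalent.

By Theorem~\ref{green} with the exponent $\delta_1$, we have $\Omega\|G(z)-(h-z)^{-1}\|\le C_eZ^{-\delta_1}\to0$, and likewise for the second atom. Hence (iii) is equivalent to
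\begin{equation}\label{res}
\Omega\,\|(h_\ell-z)^{-1}-(\widetilde h_\ell-z)^{-1}\|\longrightarrow0 .
\end{equation}
The Hausdorff distance between the spectra of two normal operators is at most the norm of their difference. Therefore \eqref{res}, Corollary~\ref{comb} and \eqref{period} imply (i).

Conversely, assume (i). The part of either spectrum at distance more than $L\Omega$ from $\omega$ contributes at most $1/L$ to \eqref{res}. The remaining eigenvalues can be paired off as $\epsilon,\widetilde\epsilon$ with $\widetilde\epsilon-\epsilon=o(\Omega)$. By Lemma~\ref{wkb} c), it suffices to show that $\|U^{\mathrm{sc}}-\widetilde U^{\mathrm{sc}}\|\to0$ for each pair.

Fix a large $R_0$. On $r\le R_0/\kappa$ both functions have mass at most $C(R_0)/T(e)\to0$. On $r\ge R_0/\kappa$ the functions $\kappa^{-4}(\Phi+\epsilon)$ and $\kappa^{-4}(\widetilde\Phi+\widetilde\epsilon)$ differ by $O(1/\kappa)$. The amplitudes thus agree up to a factor $1+o(1)$, except within $\kappa^{-3/2}$ of the turning point, where the mass is at most $C_e\kappa^{-1/4}$.

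It remains to compare the phases. Changing $\epsilon$ to $\widetilde\epsilon$ changes the phase by at most $\pi|\nu(\epsilon)-\nu(\widetilde\epsilon)|=o(1)$. At fixed $r$ and fixed energy, with $q=\phi-e$ and $\kappa r<R(e)$,
\[
\partial_\kappa\int_r^\infty[\Phi+\epsilon]_+^{1/2}=\int_{\kappa r}^{R(e)}\bigl(q^{1/2}+2eq^{-1/2}\bigr)-\kappa r\,q(\kappa r)^{1/2}.
\]
This is $O(R_0^{-1}+eT(e))$, because $\phi\le Cr^{-4}$. Hence $\limsup\|U^{\mathrm{sc}}-\widetilde U^{\mathrm{sc}}\|\le C/R_0$, and $R_0$ is arbitrary. \hfill$\square$

\section{The outermost electrons of ions}\label{sec4}

To apply Corollary~\ref{comb} at the ionization threshold, we must locate $I_N$ to within less than the distance between shells. We first show that $h$ has many levels just above and just below $-\mu$. These come from angular momenta of order $\kappa$. As before $t=Z^{1-\delta_1/2}$.

\begin{lemma}\label{many}
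Assume $m\ge\kappa^{-1/4}$. There is a constant $C_1$ such that each of the intervals
\[
[-\mu+t,-\mu+C_1t],\qquad[-\mu-C_1t,-\mu-t]
\]
contains at least $ctZ^{-1/3}$ eigenvalues of $h$, counted with multiplicity.
\end{lemma}

\begin{proof}
Let $V=\phi-m$ and $g=r^2V$, and use dots for derivatives in $\log r$. Where $g>0$, the Thomas-Fermi equation $\Delta V=c_0V^{3/2}$, $c_0=4/(3\pi)$, reads
\[
\ddot g=3\dot g+g\,(c_0rg^{1/2}-2).
\]
If $c_0rg^{1/2}\ge2$ at a critical point, then $g$ increases from there on, which contradicts \eqref{TF}. So $g$ has exactly one critical point in $\{g>0\}$, a non-degenerate maximum. Define
\[
S(\Lambda,e)=\frac1\pi\int_0^\infty[\phi-e-\Lambda^2r^{-2}]_+^{1/2}\,dr .
\]
For $0<\Lambda^2<\max g$ and $e=m$, the integrand is supported in one interval with simple turning points. Thus $S(\cdot,m)$ is smooth there, and its derivatives are continuous in $\lambda$.

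We claim that $S(\cdot,m)$ is not affine. For $\lambda=1$ this follows from the theorem of Fefferman and Seco \cite{FS2} that its second derivative does not vanish. Let $\lambda<1$. In the variable $y=1/r$ we have $\partial_y^2V=r^4\Delta V>0$. Hence $V-\Lambda^2y^2<\Lambda^2(y-y_1)(y_2-y)$ between the turning points $y_1,y_2$, and
\[
-\partial_\Lambda S=\frac\Lambda\pi\int_{y_1}^{y_2}(V-\Lambda^2y^2)^{-1/2}\,dy>1 .
\]
On the other hand, $g(r)/r\to1$ at the origin, and $g$ has a simple zero at the edge of the ion. Away from the origin the integrals defining $S(0,m)$ and $S(\Lambda,m)$ therefore differ by $O(\Lambda^2)$. Near the origin we substitute $r=\Lambda^2s$, and dominated convergence gives
\[
\lim_{\Lambda\to0}\frac{S(0,m)-S(\Lambda,m)}\Lambda=\frac1\pi\int_0^\infty\bigl(s^{1/2}-[s-1]_+^{1/2}\bigr)\frac{ds}s=1 .
\]
This proves the claim. By compactness in $\lambda$, we can choose among finitely many compact intervals one, $\mathcal I\subset(0,\max g^{1/2})$, on which $c\le|\partial_\Lambda^2S(\Lambda,m)|\le C$.

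Let $\Lambda_j=(j+\frac12)/\kappa\in\mathcal I$ and $|e-m|\le C/\kappa$. The allowed region is still a single interval. Indeed, $\phi>e$ forces $r\le2\kappa^{1/4}$, and there $r^2|e-m|=o(1)$. The proof of Lemma~\ref{wkb} b), with Airy functions at both ends, gives
\[
\cN_j(-e\kappa^4)=\bigl\lfloor\kappa S(\Lambda_j,e)+\tfrac12+O(\kappa^{-1/10})\bigr\rfloor .
\]
Also $c_1\le-\partial_eS\le c_2$ for positive constants $c_1,c_2$. Put $s=t/Z\gg\kappa^{-1/10}$ and $C_1=4c_2/c_1$. Then $h_j$ has an eigenvalue in the first interval whenever
\[
\kappa S(\Lambda_j,m)+\tfrac12\in\mathbb Z-[2c_2s,3c_2s],
\]
and in the second whenever this number lies in $\mathbb Z+[2c_2s,3c_2s]$.

Van der Corput's second derivative test gives
\[
\Bigl|\sum_{\Lambda_j\in\mathcal I}\exp\bigl(2\pi ik\kappa S(\Lambda_j,m)\bigr)\Bigr|\le C(k\kappa)^{1/2},\qquad k\ge1 .
\]
By the Erd\H os-Tur\'an inequality (see \cite{KN} for both), each of the two conditions holds for at least $cs\kappa-C\kappa^{2/3}$ values of $j$. Each such level has multiplicity at least $c\kappa$, and the lemma follows.
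\end{proof}

\begin{pro}\label{pin}
If $N\le Z-Z^{1-\delta}$, then $|I_N-\mu|+|I_{N+1}-\mu|\le Ct$.
\end{pro}

\begin{proof}
We have $m\ge cZ^{-4\delta/3}$, so Lemma~\ref{many} applies. Let $\Pi^+$ and $\Pi^-$ be the projections onto the addition and removal components of the space on which $\cL$ acts. They commute with $\cL$. On their ranges $\cL\ge-I_{N+1}$ and $\cL\le-I_N$ respectively.

The total occupation of the orbitals in the first interval of Lemma~\ref{many} is at most $K/t$. By Theorem~\ref{known} this is $o(tZ^{-1/3})$. So there is a normalized eigenfunction $u$, with eigenvalue $\epsilon\le-\mu+C_1t$, such that $\|\Pi^+Ju\|^2\ge1/2$. By \eqref{width},
\[
[-I_{N+1}-\epsilon]_+\le\sqrt2\,\|(\cL-\epsilon)\Pi^+Ju\|\le\sqrt2\,\|Xu\|\le Ct .
\]
Thus $I_{N+1}\ge\mu-Ct$. Likewise the second interval contains an eigenvalue whose eigenfunction satisfies $\|\Pi^-Ju\|^2\ge1/2$, and this gives $I_N\le\mu+Ct$.

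Now apply the first inequality to a ground state with $N-1$ electrons, and the second to one with $N+1$ electrons. Since $\mu$ decreases with $N$, we get $I_N\ge\mu-Ct$ and $I_{N+1}\le\mu+Ct$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ions}]
We have $\nu(-\mu_n)=\nu_n$. By Proposition~\ref{pin} and the choice of $\delta$,
\[
|I_{N_n}-\mu_n|/\Omega_n\le C_eZ_n^{-\delta_1/2}\longrightarrow0 .
\]
Corollary~\ref{comb} therefore gives $A_{\ell,n}(-I_{N_n}+\Omega_n\,\cdot\,)-\mathsf C_{\nu_n}\to0$. The first assertion follows, because $\tau\mapsto\mathsf C_\tau$ is a homeomorphism from $\R/\mathbb Z$ onto its image.

Suppose $\tau\ne0$, and drop the index $n$. By Lemma~\ref{wkb}, $h_\ell$ eventually has no eigenvalue within $c\Omega$ of $-\mu$, and exactly $\lfloor\nu(-\mu)\rfloor-\ell$ eigenvalues below $-\mu$. Let $P=\one(h<-\mu)P_\ell$. Proposition~\ref{pin} gives
\[
\Pi^-\le\one(\cL\le-\mu+Ct),\qquad\Pi^+\le\one(\cL>-\mu-Ct),
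\]
and $t=o(\Omega)$. Proposition~\ref{leak} at $\omega=-\mu\pm Ct$ now yields
\[
\Tr[\gamma(P_\ell-P)]+\Tr[(1-\gamma)P]=2(2\ell+1)\bigl(\|\Pi^-J(1-P)\|_\ell^2+\|\Pi^+JP\|_\ell^2\bigr)\longrightarrow0 .
\]
This proves the formula for $\Tr[\gamma P_\ell]$. The left-hand side is the expectation of the number of electrons in $P_\ell-P$ plus the number of holes in $P$. That observable takes values in $\mathbb N_0$, so it vanishes with probability tending to one.
\end{proof}

\end{document}
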